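\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\al{\alpha}
\def\la{\lambda}
\def\La{\Lambda}
\def\vp{\varphi}
\def\ep{\varepsilon}
\def\si{\sigma}
\def\G{\mathcal G}
\def\N{\mathcal N}
\def\wh{\widehat}
\def\id{\mathrm{id}}
\def\nd{\noindent}
\def\bull{\hfill$\Box$}

\begin{document}
\title{Positive loops and flexible fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Positive loop, orderability, Liouville filling, flexible Weinstein domain}
\subjclass{53D10, 53D35}
\begin{abstract}
If the boundary of a Liouville domain $X$ carries a contractible positive loop of contactomorphisms, then the product of $X$ with a Weinstein domain $Y$ of dimension at least six depends only on the almost complex manifold underlying $Y$. It follows that, up to multiplication by exotic balls, non-orderability, displaceability and subcriticality are one property.
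\end{abstract}
\maketitle

\section{Introduction}

A closed cooriented contact manifold is \emph{non-orderable} if it has a contractible loop of contactomorphisms which is positive, that is, whose velocity is everywhere positively transverse to the contact structure. We show what such a loop does to the fillings.

\begin{thm}\label{main}
Let $X$ be a Liouville domain with non-orderable boundary, and let $Y$ be a Weinstein domain of dimension $2k\geq 6$.
\begin{itemize}
\item[1)] If a Weinstein domain $Y'$ is almost symplectomorphic to $Y$, then $X\times Y\cong X\times Y'$. In particular, $X\times Y\cong X\times \C^k$ when $Y$ is contractible.
\item[2)] If $X$ is Weinstein, then $X\times Y$ is isomorphic to a flexible Weinstein domain.
\end{itemize}
The same conclusions hold if, instead of non-orderability, one assumes that $X\times T^*S^1$ is displaceable.
\end{thm}

Here $\cong$ denotes an \emph{isomorphism}: a diffeomorphism between the completions which preserves the Liouville forms up to the differential of a compactly supported function. It induces a contactomorphism of the boundaries. A diffeomorphism is an \emph{almost symplectomorphism} if it preserves the symplectic forms up to a homotopy of non-degenerate 2-forms. A domain is \emph{displaceable} if a Hamiltonian isotopy of its completion moves it off itself. All domains are connected, and we do not distinguish a domain from its completion when writing products.

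The factor $Y$ may be very rigid; for instance, $X\times T^*S^3$ is flexible whenever $X$ is a Weinstein filling of a non-orderable manifold. By the classification of flexible structures, if two such fillings $X$ and $X'$ are almost symplectomorphic, then $X\times Y\cong X'\times Y$ for every $Y$ as above.

The theorem also yields a characterization. Fix a contractible Weinstein domain $E$ of dimension at least six. One should think of an exotic ball with non-zero symplectic cohomology \cite{SS,S}. Over a field for which this cohomology is non-zero, multiplication by $E$ changes neither the homotopy type of a domain nor the vanishing or non-vanishing of its symplectic cohomology \cite{O}.

\begin{cor}\label{equiv}
For a Liouville domain $X$ the following are equivalent:
\begin{itemize}
\item[a)] the boundary of $X\times E^j$ is non-orderable for some $j\geq 0$;
\item[b)] $X\times E^j$ is displaceable for some $j\geq 0$;
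\item[c)] $X\times E^j\cong W\times\C^2$ for some $j\geq 0$ and some Liouville domain $W$.
\end{itemize}
If $X$ is Weinstein, they are also equivalent to:
\begin{itemize}
\item[d)] $X\times E^j$ is isomorphic to a flexible domain for some $j\geq 0$.
\end{itemize}
\end{cor}

Orderability was introduced by Y. Eliashberg and L. Polterovich \cite{EP}. Together with S. S. Kim they proved that the boundary of $W\times\C^2$ is never orderable \cite{EKP}. Corollary \ref{equiv} is a converse: among boundaries of Liouville domains, these examples are stably the only ones. Further non-orderable manifolds were found by J. Hedicke and E. Shelukhin \cite{HS}, among them the boundaries of subcritical Weinstein domains of dimension at least six, and an overtwisted one by Hedicke \cite{H}. In \cite{HS} flexibility is used to produce loops. We go in the opposite direction.

The consequences of a loop known so far are Floer-theoretic or dynamical. The symplectic cohomology of a Liouville filling vanishes \cite{AM,CCD,CHK}; there is contact squeezing \cite{EKP}; and, under an additional hypothesis, Legendrians have Reeb chords \cite{Sh}. Vanishing of symplectic cohomology would not be enough for Theorem \ref{main}, since it may coexist with a non-zero twisted version of that invariant, as in the examples of E. Murphy and K. Siegel \cite{MS}. For $X=\C$ the conclusions of the theorem follow from the $h$-principle for subcritical domains \cite{CE}; see \cite{EOY} for an extension to Liouville factors.

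The proof turns on the contrast which is the subject of F. Laudenbach's note \cite{L}. Legendrian immersions obey an $h$-principle and always lie on positive loops, whereas embeddings need not \cite{CFP}. We show that a positive loop on $\partial X$ erases the difference between the two: after multiplication by $X$, the regular homotopy which makes a Legendrian loose becomes an isotopy. The loop is used to separate two sheets while they cross. The extension and the suspension of loops in Section 2 follow \cite{EKP}. Related uses of products appear in \cite{DG} for Legendrians and in \cite{MS,LST} for Weinstein domains.

We do not prove that a Weinstein domain with non-orderable boundary is itself flexible, and we do not treat factors $Y$ of dimension two or four. Some stabilization is needed in Corollary \ref{equiv}: the disc is displaceable, and its boundary is orderable.

\section{Positive loops on the filling}

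Let $(\wh X,\la)$ be the completion of $X$ and $\ell_t$ its Liouville flow. The complement of the core $\bigcap_{t<0}\ell_t(X)$ is the symplectization of $\partial X$. Let $r:\wh X\to[0,\infty)$ be the continuous function with $r\circ\ell_t=e^tr$ and $X=\{r\leq 1\}$. We put $X_\ep=\{r\leq\ep\}$.

\begin{defn}
A smooth function $H$ on $\wh X$ is \emph{conical} if, outside a compact set, $H\circ\ell_t=e^tH$ for $t\geq0$. We denote by $\G$ the group of contactomorphisms of $(\wh X\times\R,\ \la+dz)$ generated by time-dependent conical Hamiltonians which do not depend on $z$.
\end{defn}

An element of $\G$ preserves $\la+dz$. It has the form $(x,z)\mapsto(u(x),z+\zeta(x))$, where $u$ is a Hamiltonian diffeomorphism and $\zeta$ has compact support. We let it act on $\wh X$ through $u$. The Hamiltonian of a path $f_t$ is given by $H_t\circ f_t=(\la+dz)(\partial_tf_t)$. If $f_t$ and $g_t$ have Hamiltonians $H_t$ and $G_t$, then $f_tg_t$ has Hamiltonian $H_t+G_t\circ f_t^{-1}$, and $f_t^{-1}$ has Hamiltonian $-H_t\circ f_t$. In particular, lower bounds valid on all of $\wh X$ add up under composition.

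A loop on $\partial X$ extends to $\wh X$ with no control of the sign near the core. The point of the next statement is that positivity can be had there too.

\begin{prop}\label{loop}
If $\partial X$ is non-orderable, then $\G$ contains a smooth contractible loop whose Hamiltonian is positive at every point of $\wh X$ and at every time.
\end{prop}

\nd{\bf Proof.} We first extend the given loop. Choose a contraction $g_{t,s}$ of it, with $g_{t,0}=g_{0,s}=g_{1,s}=\id$, and lift it to the symplectization. Let $F_{t,s}$ be the homogeneous Hamiltonian of the path $s\mapsto g_{t,s}$. Multiply $F_{t,s}$ by a function which is $0$ near the core and $1$ near infinity, and integrate in $s$. As $F_{0,s}=F_{1,s}=0$, we obtain at $s=1$ a contractible loop in $\G$. Outside a compact set it is the lift of the given loop, so its Hamiltonian $G_t$ is at least $cr$ there, for some $c>0$.

Conjugate this loop by $(x,z)\mapsto(\ell_{\log\ep}\,x,\ep z)$. The new loop $g^\ep_t$ has Hamiltonian $G_t^\ep=\ep\, G_t\circ\ell_{-\log\ep}$. Hence, with a constant $C$ independent of $\ep$,
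\begin{equation}\label{almost}
G^\ep_t\geq c\,r-C\ep\qquad\hbox{on }\wh X .
\end{equation}

Next we move some positivity onto the core. Fix a compactly supported function $b\not\equiv 0$ with $0\leq b\leq cr$, and let $\beta_t$ be its flow. Compactly supported Hamiltonian diffeomorphisms act transitively on $\wh X$. So there are $\psi_1,\dots,\psi_m\in\G$ such that the functions $b_i=b\circ\psi_i^{-1}$ have a positive sum on $X$. Put
$$\beta_{i,t}=\psi_i\beta_t\psi_i^{-1},\qquad B_t=\beta_{1,t}\cdots\beta_{m,t},$$
and let $K_t$ be the Hamiltonian of $B_t$. Then
$$K_t(B_ty)=\sum_i b_i(\beta_{i+1,t}\cdots\beta_{m,t}\,y)\geq 0 .$$
This sum is positive for $y\in X$. Indeed, let $i$ be the largest index with $b_i(y)>0$. For $j>i$ the point $y$ is a minimum of $b_j$, hence is fixed by $\beta_{j,t}$, and the $i$-th term equals $b_i(y)$. By compactness there is $a>0$, independent of $\ep$, such that
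\begin{equation}\label{spread}
K_t(B_ty)+c\,r(y)\geq a\qquad\hbox{for all }y\in\wh X,\ t\in[0,1].
\end{equation}

The path $\beta_t^{-1}g_t^\ep$ has Hamiltonian $(G^\ep_t-b)\circ\beta_t$, which is at least $-C\ep$ by (\ref{almost}). The same bound holds for its conjugate $\gamma_{i,t}=\psi_i\beta_t^{-1}g_t^\ep\psi_i^{-1}$, which ends at $\beta_{i,1}^{-1}$. Consider
$$\Phi_t=B_t\;g_t^\ep\;\gamma_{m,t}\cdots\gamma_{1,t}.$$
This is a loop. It is contractible, because contracting every occurrence of $g^\ep$ leaves $B_tB_t^{-1}$. By (\ref{almost}) and (\ref{spread}), its Hamiltonian at the point $B_ty$ is at least
$$K_t(B_ty)+c\,r(y)-(m+1)C\ep\ \geq\ a-(m+1)C\ep ,$$
which is positive when $\ep$ is small.

It remains to smooth the loop at its base point. Let $h$ be a positive conical function, with flow $h^t$. The Hamiltonian of $\Phi_t$ is positive and conical, so it is at least $a'h$ for some $a'>0$. Let $\mu$ be an increasing map of $[0,1]$ onto itself whose derivatives all vanish at both ends. The loop
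$$t\mapsto h^{a'(t-\mu(t))}\,\Phi_{\mu(t)}$$
is smooth and contractible. Since $h$ is invariant under its own flow, the Hamiltonian of this loop is at least $a'(1-\mu')h+a'\mu'h=a'h$. \bull

\medskip
On $T^*S^1$ we use the Liouville form $-p_\theta\,d\theta$.

\begin{prop}\label{disp}
If $\partial X$ is non-orderable, then $X\times T^*S^1$ is displaceable.
\end{prop}

\nd{\bf Proof.} Let $\Phi_{\theta,s}$, with $\theta\in S^1$ and $s\in[0,1]$, be a homotopy in $\G$ from the constant loop at $\id$ to the loop of Proposition \ref{loop}. Let $H_{\theta,s}$ be the Hamiltonian of $\theta\mapsto\Phi_{\theta,s}$. The maps
$$(x,z,\theta,p_\theta)\mapsto\bigl(\Phi_{\theta,s}(x,z),\ \theta,\ p_\theta+H_{\theta,s}(\Phi_{\theta,s}\,x)\bigr)$$
preserve $\la+dz-p_\theta d\theta$ and commute with the translations in $z$. They therefore cover a Hamiltonian isotopy of $\wh X\times T^*S^1$. At $s=1$ the coordinate $p_\theta$ has increased strictly, so a neighborhood of $X\times\{p_\theta=0\}$ is displaced. Conjugating by the Liouville flow of the product, we displace any given compact set. \bull

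\medskip
\nd{\bf Remark.} Proposition \ref{loop} also shows that \emph{if $\partial X$ is non-orderable, then so is $\partial(X\times Y)$ for every Liouville domain $Y$.} Indeed, let $\al$ be the contact form of $\partial Y$ and $R^t$ its Reeb flow. The manifold $(\wh X\times\partial Y,\la+\al)$ is the complement of $\partial X\times\mathrm{core}(Y)$ in the ideal boundary of the product. An element $(u,\zeta)$ of $\G$ acts on it by $(x,y)\mapsto(u(x),R^{\zeta(x)}y)$, and a path acts with the same Hamiltonian. For large $x$ we have $\zeta=0$ and $u$ commutes with $\ell_t$. There the action is induced by $u\times\id$, so it extends to the whole ideal boundary. A positive contractible loop in $\G$ thus acts as a positive contractible loop.

\section{From regular homotopies to isotopies}

Let $(N,\al)$ be a contact manifold of dimension $2d+1\geq5$, and $\La\subset N$ a closed Legendrian submanifold, possibly disconnected. We recall the stabilization of $\La$ along a solid torus (\cite{Mu}; \cite[Chapter 7]{CE}).

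Embed $\Omega=S^1\times D^{d-1}$ in $\R^d$. Denote its coordinates by $(\theta,v)$ and their conjugates by $(p_\theta,p)$. For each component of $\La$ choose a Darboux chart; the charts are pairwise disjoint and each meets only its own component. After a Legendrian isotopy, the front of $\La$ in each chart has a cusp whose two branches, over a neighborhood of $\Omega$, are $z=0$ and $z=1$. Let $\vp:D^{d-1}\to[0,2]$ be a radial non-increasing function with $\vp(0)=2$, with $\vp(v)=0$ for $|v|\geq1/2$, and with no critical values other than $0$ and $2$. Replace the lower branch by
$$z=\tau\vp(v),\qquad \tau\in[0,1].$$
The charts are taken large enough to contain the 1-jets of these functions. This defines a Legendrian regular homotopy $\La_\tau$, which has double points at $\tau=1/2$. Since $\Omega$ has Euler characteristic zero, the cited references give:

\begin{itemize}
\item[(F1)] $\La'=\La_1$ is formally Legendrian isotopic to $\La$, and each of its components is loose in the complement of the others.
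\end{itemize}

We choose $\al$ equal to $dz-p_\theta d\theta-p\,dv$ in the charts, near $\Omega$. Let $\N_\ep\subset J^1\La$ be the set where the covector and the $z$-coordinate both have norm at most $\ep$, for a metric which is the product metric on the two branches over $\Omega$. For small $\ep$, fix a tubular neighborhood $\iota:\N_\ep\to N$ of $\La$ which preserves the contact forms. We take it to be the identity in our coordinates over the lower branch, and the translation $z\mapsto z+1$ over the upper one. Adding $(d\vp,\vp)$ to $(p,z)$ over the lower branch gives a tubular neighborhood $\iota':\N_\ep\to N$ of $\La'$.

In general $\iota$ and $\iota'$ are not isotopic. This changes after taking a product.

\begin{prop}\label{cross}
Assume that $X\times T^*S^1$ is displaceable. For small $\ep$, the maps
$$\id\times\iota,\quad \id\times\iota'\ :\ X_\ep\times\N_\ep\longrightarrow(\wh X\times N,\ \la+\al)$$
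are isotopic through embeddings which preserve the contact forms.
\end{prop}

\nd{\bf Proof.} Put $Z=\wh X\times T^*S^1$, with Liouville form $\nu=\la-p_\theta d\theta$, and $Z_\ep=X_\ep\times\{|p_\theta|\leq\ep\}$. Take a compactly supported Hamiltonian isotopy displacing $Z_1$. Lift it to an isotopy
$$(w,z)\mapsto\bigl(u_s(w),\,z+\zeta_s(w)\bigr),\qquad s\in[0,1],$$
of $Z\times\R$ which preserves $\nu+dz$, and set $\eta_s=\nu(\partial_su_s)+\partial_s\zeta_s$. Conjugating by the Liouville flow of $Z$, and rescaling $z$ accordingly, we obtain for each $\ep$ such an isotopy with
\begin{equation}\label{small}
u_1(Z_\ep)\cap Z_\ep=\emptyset,\qquad |\zeta_s|,\ |\eta_s|,\ |p_\theta\circ u_s|\leq C\ep\ \hbox{ on }Z_\ep .
\end{equation}
The constant $C$ does not depend on $\ep$.

We modify $\id\times\iota$ only over the lower branch of each chart, and it is enough to look at one chart. There, the circle direction of $\Omega$ lets us group the coordinates as $(w,v,p,z)$, with $w=(x,\theta,p_\theta)\in Z$. The contact form reads $\nu+dz-p\,dv$. On the source we have $w\in Z_\ep$, $|p|\leq\ep$ and $|z|\leq\ep$.

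Let $\chi:D^{d-1}\to[0,1]$ be equal to $1$ for $|v|\leq1/2$ and to $0$ near $|v|=1$. For $(\tau,s)\in[0,1]^2$ put $\si=s\chi(v)$ and
$$F_{\tau,s}(w,v,p,z)=\bigl(u_\si(w),\ v,\ p+\tau d\vp+\eta_\si(w)\,d\si,\ z+\tau\vp+\zeta_\si(w)\bigr).$$
Under this map $\nu+dz$ pulls back to $\nu+dz+\eta_\si d\si+\tau d\vp$. Hence $F_{\tau,s}$ preserves the contact form. It is injective: from the image one recovers $v$, then $w$, then $p$ and $z$. It is the identity near $|v|=1$, so it extends by $\id\times\iota$ to an immersion of $X_\ep\times\N_\ep$. We have $F_{0,0}=\id\times\iota$ and $F_{1,0}=\id\times\iota'$.

By (\ref{small}), the projection to $N$ of the moving part lies within $O(\ep)$ of the 1-jet of $\tau\vp$ over $\Omega$. For small $\ep$ it therefore stays in the chart, and the only other part of the image which it can meet is the one over the upper branch. That part is contained in
$$U=\{w\in Z_\ep,\ |p|\leq\ep,\ |z-1|\leq\ep\}.$$
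We let $(\tau,s)$ run along three sides of the square,
$$(0,0)\to(0,1)\to(1,1)\to(1,0),$$
and check that the moving part misses $U$.

\begin{itemize}
\item[i)] On the first side $\tau=0$, so $z=O(\ep)$ on the moving part.
\item[ii)] On the second side $s=1$. Where $|v|\geq1/2$ we have $\vp=0$, and again $z=O(\ep)$. Where $|v|\leq1/2$ we have $\si=1$, so the first component lies in $u_1(Z_\ep)$, which is disjoint from $Z_\ep$.
\item[iii)] On the third side $\tau=1$. A point of intersection with $U$ would give $|\vp-1|+|d\vp|=O(\ep)$. But $1$ is a regular value of $\vp$, so this sum is bounded below by a positive constant independent of $\ep$.
\end{itemize}

For small $\ep$, all the maps along this path are thus embeddings. \bull

\section{Towards an isomorphism}

We need two more facts about flexible domains, that is, Weinstein domains whose critical handles are attached along loose links. Subcritical domains are flexible.

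\begin{itemize}
\item[(F2)] Two almost symplectomorphic flexible Weinstein domains of dimension at least six are Weinstein homotopic, up to a diffeomorphism \cite[Chapter 14]{CE}.
\item[(F3)] The product of a Weinstein domain with a flexible Weinstein domain is flexible, up to Weinstein homotopy \cite[Section 3]{MS}.
\end{itemize}

The reason for (F3) is that each critical attaching sphere of the product contains the product of a Lagrangian disc with a loose chart. It is used only in the statements which concern flexibility. Recall also that Liouville homotopic domains are isomorphic \cite[Chapter 11]{CE}. Conversely, an isomorphism gives a Liouville homotopy by linear interpolation of the forms. Hence isomorphisms are compatible with products.

Let $Y$ be a Weinstein domain of dimension $2k\geq6$. After a Weinstein homotopy, $Y$ is obtained from a subcritical domain $Y_0$ by attaching $k$-handles along a link $\La$ of parametrized Legendrian spheres in $N=\partial Y_0$. Let $Y^f$ be the result of attaching them along the link $\La'$ of Section 3. By (F1), the domain $Y^f$ is flexible and almost symplectomorphic to $Y$.

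\begin{prop}\label{absorb}
If $X\times T^*S^1$ is displaceable, then $X\times Y\cong X\times Y^f$.
\end{prop}

\nd{\bf Proof.} We first describe the completion $\wh Y$. The model for a handle is $\R^{2k}$, with coordinates $(q,y)$, Liouville form $2y\,dq+q\,dy$ and Liouville flow
$$(q,y)\mapsto(e^{-t}q,\,e^{2t}y).$$
The hypersurface $|q|=1$ is a copy of $J^1S^{k-1}$. Taking one model for each component of $\La$, we view $\N_\ep$ as a subset of these hypersurfaces. Let $\Gamma$ be the union of the cocores $\{q=0\}$. Then $\wh Y$ is the union of two open sets: $\wh Y_0$, and the union of $\Gamma$ with all the Liouville trajectories through the interior of $\N_\ep$. They are glued by the map which extends $\iota$ and commutes with the flows. In particular $\wh Y=\wh Y_0\sqcup\Gamma$ as a set. The same description holds for $\wh{Y^f}$, with $\iota'$ in place of $\iota$.

Now multiply by $\wh X$. For $T\in\R$, let $A_T$ be the union of the images of $\mathrm{Int}(X_\ep\times\N_\ep)$ under the Liouville flow of the product, at all times $t>T$. Put
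$$H_T=A_T\cup(\wh X\times\Gamma).$$
This set is open. Indeed, let $(x,q,y)$, with $q\neq0$, tend to a point of $\wh X\times\Gamma$. Its backward trajectory reaches $|q|=1$ after the time $t=-\log|q|$, which tends to $+\infty$. It does so at the point $(\ell_{-t}x,\ q/|q|,\ |q|^2y)$, which eventually lies in the interior of $X_\ep\times\N_\ep$.

Thus, for every $T$, the manifold $\wh X\times\wh Y$ is obtained by gluing $H_T$ to $\wh X\times\wh Y_0$ along $A_T$. The complement of $\wh X\times\mathrm{core}(Y_0)$ in $\wh X\times\wh Y_0$ is the symplectization of $(\wh X\times N,\la+\al)$, and the gluing map is the symplectization of $\id\times\iota$. The manifold $\wh X\times\wh{Y^f}$ is obtained from the same two pieces by means of $\id\times\iota'$.

By Proposition \ref{cross} and the isotopy extension theorem, there is a compactly supported contact isotopy $\Psi_s$ of $\wh X\times N$ with
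$$\Psi_1\circ(\id\times\iota)=\id\times\iota'.$$
Lift it to the symplectization, and cut off its Hamiltonian near the negative end. The cut-off Hamiltonian extends by zero to $\wh X\times\wh Y_0$; let $\wh\Psi$ be its time-one map. Above some level, $\wh\Psi$ is the lift of $\Psi_1$. Below some level, and away from the support of $\Psi_s$, it is the identity. Consequently it preserves the Liouville form up to the differential of a compactly supported function $S$.

For large $T$, the map $\wh\Psi$ intertwines the two gluing maps on $A_T$, and $S$ vanishes there. So $\wh\Psi$ and the identity of $H_T$ fit together into a diffeomorphism
$$\wh X\times\wh Y\longrightarrow\wh X\times\wh{Y^f}$$
which preserves the Liouville forms up to $dS$. \bull

\medskip
\nd{\bf Proof of Theorem \ref{main}.} By Proposition \ref{disp}, under either hypothesis $X\times T^*S^1$ is displaceable. If $Y'$ is almost symplectomorphic to $Y$, then $Y^f\cong(Y')^f$ by (F2). Proposition \ref{absorb} gives
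$$X\times Y\cong X\times Y^f\cong X\times(Y')^f\cong X\times Y'.$$
A contractible Weinstein domain of dimension at least six has a simply connected boundary, so it is diffeomorphic to a ball. It is then almost symplectomorphic to the standard ball. This proves 1). Point 2) follows from Proposition \ref{absorb} and (F3). \bull

\medskip
\nd{\bf Proof of Corollary \ref{equiv}.} Let $2k$ be the dimension of $E$. If a) or b) holds for some $j$, then Theorem \ref{main} applies to $X\times E^j$; in case b), note that the product of a displaceable domain with $T^*S^1$ is displaceable. Therefore
$$X\times E^{j+1}\cong X\times E^j\times\C^k,$$
which is c). Conversely, c) implies b) by a translation in $\C^2$. It implies a) by the theorem of \cite{EKP} that the boundary of $W\times\C^2$ is non-orderable.

Suppose that $X$ is Weinstein. The displayed isomorphism shows that a) implies d). If $X\times E^j$ is isomorphic to a flexible domain $V$, then $V\times E$ is flexible by (F3), and it is almost symplectomorphic to the subcritical domain $V\times\C^k$. By (F2) the two are isomorphic, and c) follows. \bull

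\end{document}
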